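\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\title{Finding Many Empty Triangles with a Common Edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a finite planar set $P$ in general position, let $\deg(P)$ be the largest number of empty triangles of $P$ that share an edge. More than thirty years ago, B\'ar\'any conjectured that $\deg(P)$ tends to infinity with $|P|$. We prove the conjecture: every set of $n$ points satisfies $\deg(P)=\Omega((\log\log n)^{c})$ for an absolute constant $c>0$. A random placement argument shows that a large set of small degree contains a perturbed grid, and a packing argument shows that a perturbed grid forces a large degree in every superset. The same bound follows for empty simplices with a common facet in every fixed dimension $d\geq 2$.
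\end{abstract}

\section{Introduction}\label{sec:intro}

A finite set $P\subset\RR^2$ is in \emph{general position} if no line contains three of its points. A triangle with vertices in $P$ is \emph{empty} if it contains no further point of $P$. The \emph{degree} of a pair $\{a,b\}\subset P$ is the number of empty triangles having $ab$ as an edge, and $\deg(P)$ is the maximum degree of a pair.

Every set of $n$ points in general position spans $\Omega(n^2)$ empty triangles, and Katchalski and Meir~\cite{KM88} showed that some sets span only $O(n^2)$. So the average degree of a pair can stay bounded. B\'ar\'any conjectured that the maximum cannot. The problem was published by Erd\H{o}s~\cite{Er92} in 1992; see also~\cite{BK01,BMR13,BMP05}.

\begin{conjecture}[B\'ar\'any]\label{con:barany}
For every $D$, every sufficiently large planar set $P$ in general position satisfies $\deg(P)>D$.
\end{conjecture}

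The best earlier lower bound for arbitrary sets that we know of is a constant: $\deg(P)\geq 10$ for large $P$, due to B\'ar\'any and K\'arolyi~\cite{BK01}. In the other direction, a perturbed lattice of B\'ar\'any and Valtr~\cite{BV04} has degree $O(\sqrt n)$; see~\cite{BMR13} for both facts. Random sets are better understood. B\'ar\'any, Marckert, and Reitzner~\cite{BMR13} proved that $n$ uniform random points in a convex body have expected degree $\Omega(n/\log n)$.

\medskip\noindent\textbf{Our Results.}
We confirm Conjecture~\ref{con:barany}. The exponents below have not been optimized.

\begin{theorem}\label{thm:main}
Every set $P$ of $n$ points in general position in the plane satisfies $\deg(P)=\Omega\big((\log\log n)^{1/122}\big)$.
\end{theorem}

Let $G(N)=\{-N,\ldots,N\}^2$. A map $\varphi\colon G(N)\to\RR^2$ is \emph{orientation preserving} if it takes every noncollinear triple to a triple with the same orientation; collinear triples are unrestricted. If such a map has its image in $P$, we say that $P$ \emph{contains a perturbed $N$-grid}. Theorem~\ref{thm:main} is a consequence of the next two results.

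\begin{theorem}\label{thm:force}
If a finite set $P$ in general position contains a perturbed $N$-grid, then $\deg(P)=\Omega(N^{1/20})$.
\end{theorem}

\begin{theorem}\label{thm:find}
There is an absolute constant $C$ such that the following holds for all integers $D,N\geq2$. If $P$ is a set of $n$ points in general position, $\deg(P)\leq D$, and $\log\log n\geq CDN^6\log(DN)$, then $P$ contains a perturbed $N$-grid.
\end{theorem}

In a density-restricted set a grid is easier to find, and one logarithm disappears.

\begin{theorem}\label{thm:dense}
Fix $\alpha>0$. If $P$ is a set of $n$ points in general position with minimum distance $1$ and diameter at most $\alpha\sqrt n$, then $\deg(P)=\Omega_\alpha\big((\log n)^{1/11}\big)$.
\end{theorem}

Our proof bears some resemblance to the method by which Valtr~\cite{Va92} in the plane, and Dumitrescu and T\'oth~\cite{DT22} in space, found large convex subsets of density-restricted sets. They fix a system of thin caps, every transversal of which is in convex position, and place it at random. Many caps are then nonempty, by an estimate on pairs of points: the angular effect of a point at distance $j$ decays like $1/j$, and the minimum distance limits the number of such points.

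Both parts of this method have loose analogues here. For Theorem~\ref{thm:find}, we place thin regions whose transversals are perturbed grids. Lebesgue measure says nothing about an arbitrary set, so the position and the scale are drawn at random in coordinates that count the points below a line. For Theorem~\ref{thm:force}, we sum the angular effects of the points near a locally closest pair.

Several ingredients are borrowed. The coordinates come from generalized ham-sandwich cuts~\cite{BHJ08,SZ10}. Lemma~\ref{lem:block} is a local use of the mutually avoiding sets of Aronov et al.~\cite{AEG94}; approximate avoidance and levels were applied to crossing families by Pach, Rubin, and Tardos~\cite{PRT21} and by Gehrunger~\cite{Ge26}. The choice of scale in Lemma~\ref{lem:window} is a martingale argument of the kind known as quantitative differentiation~\cite{Ch12}. The only substantial result that we use without proof is Theorem~\ref{thm:rigid}.

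\smallskip\noindent\textbf{Definitions and notations.}
We assume that the points of $P$ have distinct $x$-coordinates. Lines are nonvertical and are identified with affine functions of $x$. A line is \emph{spanned} by a set if it contains two of its points. We write $X<Y$ if every point of $X$ is to the left of every point of $Y$. A \emph{slab} is the intersection of $P$ with a vertical strip; a triangle that is empty in a slab is also empty in $P$. A \emph{prefix} or \emph{suffix} of a set is its part to the left or right of a vertical line. For $U\subseteq P$, the \emph{rank} $F_U(\ell)$ is the number of points of $U$ strictly below the line $\ell$. We write $\log$ and $\ln$ for the binary and natural logarithms.

\section{Preliminaries}\label{sec:prelim}

\noindent\textbf{Rigidity of the grid.}
Part of any large perturbed grid is close to an affine image of a true grid. This was proved by Ne\v{s}et\v{r}il and Valtr~\cite{NV98}. We need the quantitative version.

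\begin{theorem}[B\'ar\'any, P\'or, and Valtr~\cite{BPV22}]\label{thm:rigid}
For every positive integer $L$ and every $\eps\in(0,1)$, there is $N=O(L^4\eps^{-2})$ with the following property. If $\varphi\colon G(N)\to\RR^2$ is orientation preserving, then there are an affine transformation $\psi$ and a point $z_0\in\ZZ^2$ such that $z_0+G(L)\subset G(N)$ and $|\psi(\varphi(z))-z|<\eps$ for all $z\in z_0+G(L)$.
\end{theorem}

\noindent\textbf{Ranks of lines.}
We repeatedly use the following observation:
\begin{equation}\label{eq:sign}
\text{if } F_U(\ell)<F_U(\ell'), \text{ then some } (x,y)\in U \text{ satisfies } \ell(x)\leq y<\ell'(x).
\end{equation}
Let $X<Y$ be subsets of $P$. An \emph{$XY$-line} passes through a point of $X$ and a point of $Y$. The \emph{rank pair} of an arbitrary line $\ell$ is $(F_X(\ell),F_Y(\ell))$. The first lemma is known~\cite{SZ10}.

\begin{lemma}\label{lem:bijection}
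Every element of $\{0,\ldots,|X|-1\}\times\{0,\ldots,|Y|-1\}$ is the rank pair of exactly one $XY$-line, and all $XY$-lines arise in this way.
\end{lemma}
\begin{proof}
Separate $X$ from $Y$ by a vertical line. Given two distinct $XY$-lines, one is strictly above the other throughout one of the two open sides, and it has a strictly larger rank on that side. So the $|X||Y|$ lines have distinct rank pairs, all in the stated range.
\end{proof}

\begin{lemma}\label{lem:monotone}
The inequality $F_U(\ell)\leq F_U(\ell')$ holds in each of the following cases.
\begin{enumerate}[{\rm (i)}]
\item $X<U<Y$, $F_X(\ell)<F_X(\ell')$, and $F_Y(\ell)<F_Y(\ell')$.
\item $U<X$, $F_X(\ell)<F_X(\ell')$, and $F_Y(\ell)>F_Y(\ell')$.
\item $U$ is a prefix of $X$, $F_X(\ell)\leq F_X(\ell')$, and $F_Y(\ell)\geq F_Y(\ell')$, where the last inequality is strict or $\ell$ contains a point of $Y$.
\end{enumerate}
The mirror images of {\rm (ii)} and {\rm (iii)} hold for $U>Y$ and for suffixes of $Y$.
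\end{lemma}
\begin{proof}
Parts (i) and (ii) follow from~\eqref{eq:sign}, since $\ell'-\ell$ is affine. In (iii), the function $\ell'-\ell$ is nonpositive at the abscissa of some point of $Y$. If $F_U(\ell)>F_U(\ell')$, then $F_{X\setminus U}(\ell)<F_{X\setminus U}(\ell')$. From left to right, $\ell'-\ell$ would then take a negative, a positive, and a nonpositive value, which is impossible.
\end{proof}

The next lemma is the only point at which empty triangles enter the proof of Theorem~\ref{thm:find}. A \emph{block} is a set of the form $\{i-1,i,i+1\}\times\{j-1,\ldots,j+D\}$.

\begin{lemma}\label{lem:block}
Suppose that $\deg(P)\leq D$ and that $X\cup Y$ is a slab. Then every block contained in $[0,|X|-1]\times[0,|Y|-1]$ contains the rank pair of a line spanned by $X$ or by $Y$.
\end{lemma}
\begin{proof}
Suppose that the block written above contains no such rank pair. Let $ab$, with $a\in X$ and $b\in Y$, have rank pair $(i',j')$, where $i'\in\{i,i+1\}$ and $j\leq j'<j+D$. Rotate this line about $a$, raising its right end, until it meets another point of $X\cup Y$. This happens before it becomes vertical, as some point of $Y$ lies above $ab$. If the new point were in $X$, the rank pair would be $(i',j'+1)$ or $(i'-1,j'+1)$, which is excluded. So we reach the $XY$-line with rank pair $(i',j'+1)$.

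It follows that the $XY$-lines with rank pairs $(i,j')$, $j\leq j'\leq j+D$, pass through a common point $a\in X$ and through distinct points $b_{j'}\in Y$. Likewise, those with rank pairs $(i+1,j')$ pass through a common point $a'\in X$.

Now rotate $ab_{j'}$ about $b_{j'}$, raising its left end, until it meets another point of $X\cup Y$. A point of $Y$ would give the rank pair $(i+1,j')$ or $(i+1,j'-1)$, which is excluded. So we reach the $XY$-line with rank pair $(i+1,j')$, and the new point is $a'$. The rotation sweeps the triangle $aa'b_{j'}$, which is therefore empty. Thus $\{a,a'\}$ has degree at least $D+1$, a contradiction.
\end{proof}

\section{Grids force a large degree: Proof of Theorem~\ref{thm:force}}\label{sec:force}

\begin{lemma}\label{lem:shadow}
Let $P$ be a finite set in general position that has a point within distance $1/10$ of every point of $G(L)$. Then $\deg(P)\geq L^{1/5}/30$.
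\end{lemma}
\begin{proof}
Put $D=\deg(P)\geq1$ and $K=100D$, and suppose that $L>(30D)^5$.

\smallskip\noindent\textbf{A locally closest pair.}
Start with points $a,a'\in P$ within $1/10$ of $(0,0)$ and $(1,0)$. As long as the disk of radius $K|aa'|$ about $a$ contains distinct points $b,b'\in P$ with $|bb'|<0.9|aa'|$, replace $(a,a')$ by $(b,b')$. The process ends because $P$ is finite, and $a$ moves by at most $1.2K\sum_{i\geq0}0.9^i=12K$ in total. The final point $a$ is thus within $13K\leq L/2$ of the origin. Every point at distance $L/2$ from $a$ is within distance $1$ of $P$. Hence every ray from $a$ makes an angle of at most $4/L$ with a segment $ap$, where $p\in P\setminus\{a\}$.

\smallskip\noindent\textbf{Shadows.}
Apply a similarity so that $a=(0,0)$ and $a'=(1,0)$. Define the \emph{shadow} of a point $p=(x,y)$ with $y>0$ as the interval
\[ I(p)=\left[\frac{x-1}{y},\ \frac{x}{y}\right]. \]
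Its endpoints are the cotangents of the directions from $a'$ and from $a$ to $p$. So if $z$ lies in the triangle $aa'p$ and above its base, then $I(p)\subseteq I(z)$. Let $Z$ be the set of points $z\in P$ above the $x$-axis for which $aa'z$ is empty; we have $|Z|\leq D$. For any $p\in P$ above the axis, a lowest point of $P\setminus\{a,a'\}$ in the triangle $aa'p$ belongs to $Z$. Therefore the shadows of $Z$ cover all shadows of $P$.

Let $K\leq t\leq\sqrt L/10$. The angle $\operatorname{arccot}t$ is at least $1/(2t)$, and $4/L\leq1/(4t)$. So some $p=(x,y)\in P$ with $y>0$ satisfies
\[ \left|\frac xy-t\right|\leq\frac{4/L}{\sin^2(1/(4t))}\leq\frac{68t^2}{L}<1. \]
Consequently, the shadows of $Z$, each extended by $1$ at both ends, cover $[K,\sqrt L/10]$.

\smallskip\noindent\textbf{The total size of the shadows.}
We use the measure $dt/t$ on $[K,\infty)$. The extensions have total measure at most $2D/K=1/50$. If the shadow of $z=(x,y)\in Z$ meets $[K,\infty)$, then $0<y\leq x/K$. When $x>1$, this shadow has measure at most $\ln\frac{x}{x-1}\leq\frac1{x-1}$. In particular, the points with $x>K/4$ contribute at most $D/(25D-1)\leq1/24$.

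The remaining points have $0<x\leq K/4$ and $0<y\leq1/4$. These points, together with $a$ and $a'$, are pairwise at least $0.9$ apart, so their abscissas differ by at least $0.86$. All of them therefore lie to the right of $a'$, and the $j$th from the left has $x-1\geq0.86j$. Adding up,
\[ \ln\frac{\sqrt L}{1000D}\ \leq\ \frac1{50}+\frac1{24}+\sum_{j=1}^{D}\frac1{0.86j}\ \leq\ 1.3+1.2\ln D. \]
But $L>(30D)^5$ makes the left side larger than $1.5+1.5\ln D$, a contradiction.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:force}.}
We may assume that $N$ is large. Apply Theorem~\ref{thm:rigid} with $\eps=1/10$ and $L=\Omega(N^{1/4})$. The map $\psi$ is invertible, since its image contains noncollinear points, so it preserves the degree. Lemma~\ref{lem:shadow}, applied to $\psi(P)-z_0$, gives $\deg(P)=\Omega(N^{1/20})$. \qed

\section{Finding a grid: Proof of Theorem~\ref{thm:find}}\label{sec:find}

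Set
\[ \Gamma=2050,\qquad \gamma=\Gamma^{-2},\qquad \kappa=\frac{\gamma}{10N^2},\qquad \mu=\kappa^3,\qquad \sigma=\frac{\mu}{10}. \]
Let $J$ be the smallest even positive integer for which $\eta:=2\pi/J\leq\sigma/(10^5D)$. Let $r$ be the smallest power of $2$ that exceeds both $\eta^{-6J-7}$ and a sufficiently large absolute constant, and put $q=r^{23}$. In particular, $D\leq r$. All constants hidden in this section are absolute.

We have $\log\log\big(4q^{q^8}\big)=O(J\log J)$ and $J=O(DN^6)$. After passing to a slab, we may thus assume that $n=4q^{q^8}$. Divide $P$ into \emph{slices} $S_1<\cdots<S_r$ of equal size. A \emph{band} is a union of consecutive slices. Let $A$ and $B$ be the left and right halves of $P$, and assign to every line the coordinates
\[ \rho(\ell)=(F_A(\ell),F_B(\ell)). \]
For an integer point $z\in[0,n/2-1]^2$, let $\ell_z$ be the $AB$-line with $\rho(\ell_z)=z$, given by Lemma~\ref{lem:bijection}. For other $z$ in this square, define $\ell_z$ by rounding $z$ to a nearest integer point.

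We first find a window of coordinates in which the rank in every slice is nearly an affine function of $\rho$. Next we show that the directions of the gradients of these functions fill an arc with only small gaps. Finally, these directions serve as abscissas for placing the grid.

\subsection{A random window}

\begin{lemma}\label{lem:window}
There are an integer $h\geq r^{22}$, a square $W=w+[-h,h]^2\subset[0,n/2-1]^2$ with $w\in\ZZ^2$, and affine functions $\Lambda_k(z)=c_k+g_k\cdot z$ for $k=1,\ldots,r$, such that:
\begin{enumerate}[{\rm (i)}]
\item $\sum_{k\leq r/2}g_k=(1,0)$, $\sum_{k>r/2}g_k=(0,1)$, and $|g_k|\leq3r^2$ for all $k$.
\item $|F_{S_k}(\ell)-\Lambda_k(\rho(\ell))|\leq r^{-20}h$ for all $k$ and all lines $\ell$ with $\rho(\ell)\in W$.
\item Among the lines with $\rho(\ell)\in W$, at most $512h^2$ are spanned by $P$, and at most $512h^2/r$ contain two points of a common slice.
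\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal U$ consist of the $r$ bands $S_1\cup\cdots\cup S_k$ with $k\leq r/2$ and $S_k\cup\cdots\cup S_r$ with $k>r/2$. For $U\in\mathcal U$, put $f_U(i,j)=F_U(\ell_{(i,j)})$. By Lemma~\ref{lem:monotone}(iii), if $U\subseteq A$, then $f_U$ is nondecreasing in $i$ and nonincreasing in $j$. If $U\subseteq B$, the two variables exchange roles. For a half-open square $Q$ with integer corners, let $\nabla_U(Q)$ be the average of
\[ \big(f_U(i+1,j)-f_U(i,j),\ f_U(i,j+1)-f_U(i,j)\big) \]
over the integer points $(i,j)$ of $Q$.

\smallskip\noindent\textbf{Choosing the position and the scale.}
Let $Q_0=[0,n/4)^2$. For $0\leq t<q^8$, divide $Q_t$ into $q^2$ equal half-open squares, its \emph{children}, and let $Q_{t+1}$ be a uniformly random child. Choose $t$ uniformly from $\{0,\ldots,q^8-1\}$, independently of this sequence. Put $Q=Q_t$ and denote its side length by $4h$. Then $h$ is an integer and $h\geq q/4\geq r^{22}$.

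Fix $U$ and one of the two coordinates, and let $Z_t$ be the absolute value of this coordinate of $\nabla_U(Q_t)$. The coordinate has a constant sign, so $(Z_t)$ is a nonnegative martingale. Also $Z_0\leq2$, because $0\leq f_U\leq n/2$. Hence $\Pr[Z_t>r^2]\leq2/r^2$.

For $\phi(x)=1/(1+x)$ and $x,y\geq0$, we have
\[ \phi(y)-\phi(x)-\phi'(x)(y-x)=\frac{(y-x)^2}{(1+x)^2(1+y)}. \]
This is always nonnegative, and it is at least $1/(2q^5)$ if $x\leq r^2$ and $|y-x|\geq1/q$. Call $Q_t$ \emph{uneven} if $Z_t\leq r^2$ and the value at some child differs from $Z_t$ by more than $1/q$. At an uneven square, the conditional expectation of $\phi(Z_{t+1})-\phi(Z_t)$ is at least $1/(2q^7)$. Since $0<\phi\leq1$, the expected number of uneven squares in the sequence is at most $2q^7$. So $Q$ is uneven with probability at most $2/q$.

Given $t$, a fixed line has $\rho(\ell)\in Q$ with probability at most $256h^2/n^2$. There are fewer than $n^2/2$ lines spanned by $P$, and fewer than $n^2/(2r)$ of them contain two points of a common slice. By Markov's inequality, each of the two bounds in (iii), with $Q$ in place of $W$, fails with probability at most $1/4$.

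As $2r(2/r^2+2/q)+1/2<1$, we can fix a square $Q$ for which none of these events occurs, for any $U$ and either coordinate. Let $W$ be the concentric closed square of side $2h$. Then (iii) holds.

\smallskip\noindent\textbf{Approximate linearity.}
By symmetry, consider $U\subseteq A$. Write $f=f_U$ and $\nabla_U(Q)=(\alpha,\beta)$, so that $|\alpha|,|\beta|\leq r^2$. Translate the coordinates so that $Q=[0,qb)^2$, where $b=4h/q$. Put $f_{u,v}=f(ub,vb)$. Let $V_{u,v}$ and $H_{u,v}$ be the averages of $f$ over the integer points of $\{ub\}\times[vb,vb+b)$ and of $[ub,ub+b)\times\{vb\}$, respectively. For $0\leq u,v<q$, the choice of $Q$ gives
\begin{equation}\label{eq:steps}
|V_{u+1,v}-V_{u,v}-\alpha b|\leq b/q,\qquad |H_{u,v+1}-H_{u,v}-\beta b|\leq b/q.
\end{equation}
Monotonicity gives
\[ V_{u,v}\leq f_{u,v}\leq H_{u,v},\qquad H_{u,v+1}\leq f_{u+1,v+1}\leq V_{u+1,v}. \]
It follows that $H_{u,v}-V_{u,v}\leq(H_{u,v}-H_{u,v+1})+(V_{u+1,v}-V_{u,v})=O(r^2b)$. Thus both averages are within $O(r^2b)$ of $f_{u,v}$. Summing~\eqref{eq:steps} along a column and then along a row, we obtain
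\[ f(i,j)=f(0,0)+\alpha i+\beta j+O(r^2b) \]
at all points $(i,j)=(ub,vb)$ with $0\leq u,v<q$. By monotonicity, the estimate extends to all integer points of $[0,(q-1)b]^2$.

If $\ell$ is any line with $\rho(\ell)=(i,j)\in W$, then $f(i,j+1)\leq F_U(\ell)\leq f(i,j-1)$ by Lemma~\ref{lem:monotone}(iii). So $F_U(\ell)$ is within $O(r^2b)=O(r^{-21}h)$ of an affine function of $\rho(\ell)$ with gradient $\nabla_U(Q)$.

Each $F_{S_k}$ is one of the functions $F_U$ or the difference of two consecutive ones. Define $\Lambda_k$ accordingly. This yields (ii) and the bound on $|g_k|$. The sums in (i) telescope to the gradients of $f_A(i,j)=i$ and $f_B(i,j)=j$.
\end{proof}

\subsection{Counting lines in the window}

We say that $\ell$ is \emph{in the window} if $\rho(\ell)\in W$. For a band $U$, let $\Lambda_U$ and $g_U$ be the sums of $\Lambda_k$ and $g_k$ over its slices. Put $E=r^{-18}h\geq1$. Then $|g_U|\leq3r^3$, and, allowing for rounding,
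\begin{equation}\label{eq:linear}
|F_U(\ell)-\Lambda_U(z)|\leq E \qquad\text{if } z\in W \text{ and either } \rho(\ell)=z \text{ or } \ell=\ell_z.
\end{equation}

\begin{lemma}\label{lem:count}
Let $X<Y$ be bands, and let $\Delta=|\det(g_X,g_Y)|$.
\begin{enumerate}[{\rm (i)}]
\item At most $(4\Delta+r^{-14})h^2$ of the $XY$-lines are in the window.
\item If $\Delta\geq r^{-2}$, then at least $\Delta h^2/2$ of the $XY$-lines are in the window.
\item If $\Delta\geq r^{-2}$ and $X\cup Y$ is a band, then at least $\Delta h^2/(18D)$ lines in the window are spanned by $X$ or by $Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Lambda=(\Lambda_X,\Lambda_Y)$. The parallelogram $\Lambda(W)$ has area $4\Delta h^2$ and perimeter $O(r^3h)$. By Lemma~\ref{lem:bijection} and~\eqref{eq:linear}, the rank pairs of the $XY$-lines in the window are distinct integer points within distance $2E$ of it. There are at most $4\Delta h^2+O(r^3hE)$ such points, which proves (i).

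Now assume that $\Delta\geq r^{-2}$, and let $\Pi=\Lambda(w+[-h/2,h/2]^2)$. We claim that $\Pi\subset[0,|X|-1]\times[0,|Y|-1]$, and that every line with rank pair in $\Pi$ is in the window.

Take $y=\Lambda(z)\in\Pi$. The map $\Lambda^{-1}$ has Lipschitz constant $O(r^3/\Delta)=O(r^5)$. The four points $\Lambda^{-1}(y+(\pm2E,\pm2E))$ are thus within $O(r^{-13}h)$ of $z$, and they lie in $W$. Denote the corresponding lines by $\ell^{\pm\pm}$. By~\eqref{eq:linear}, their rank pairs differ from $y$ by at least $E$ in each coordinate, with the indicated signs. This proves the first assertion.

Let $\ell$ have rank pair $y$. Let $U$ be a band that is disjoint from $X\cup Y$, or is a prefix of $X$, or is a suffix of $Y$. By Lemma~\ref{lem:monotone}, $F_U(\ell)$ lies between $F_U(\ell^{--})$ and $F_U(\ell^{++})$ if $X<U<Y$, and between $F_U(\ell^{-+})$ and $F_U(\ell^{+-})$ otherwise. In both cases,~\eqref{eq:linear} gives
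\[ F_U(\ell)=F_U(\ell_z)+O(r^{-10}h). \]
Each of $F_A$ and $F_B$ is a signed sum of at most six such functions $F_U$. So $\rho(\ell)$ is within $O(r^{-10}h)$ of $z$, and it lies in $W$. The claim follows.

The parallelogram $\Pi$ has area $\Delta h^2$ and perimeter $O(r^3h)$. It contains at least $\Delta h^2-O(r^3h)\geq\Delta h^2/2$ integer points, and (ii) follows from Lemma~\ref{lem:bijection}. In a tiling of $\ZZ^2$ by blocks, the number of blocks inside $\Pi$ is at least
\[ \frac{\Delta h^2-O(Dr^3h)}{3(D+2)}\geq\frac{\Delta h^2}{18D}, \]
since $D\leq r$ and $h\geq r^{22}$. Part (iii) now follows from Lemma~\ref{lem:block}.
\end{proof}

Call $|g_k|$ the \emph{mass} of $S_k$. We have
\begin{equation}\label{eq:dets}
1\leq\sum_{k<l}|\det(g_k,g_l)|\leq1025.
\end{equation}
The lower bound holds because $\det(g_A,g_B)=1$. For the upper bound, the terms smaller than $r^{-2}$ add up to at most $1$, and the others to at most $1024$ by Lemmas~\ref{lem:count}(ii) and~\ref{lem:window}(iii). Moreover,
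\[ |g_k|\leq|\det(g_k,g_A)|+|\det(g_k,g_B)|\leq\sum_l|\det(g_k,g_l)|, \]
so the total mass is at most $\Gamma$.

\subsection{The directions of the slices}

A slice $S_k$ is \emph{significant} if $|g_k|\geq r^{-2}$, and its \emph{direction} is then $g_k/|g_k|$. Divide the unit circle into $J$ arcs of length $\eta$, called \emph{bins}. There are at most $r$ directions, so we can rotate the bins to keep every direction at angular distance at least $\eta/(2r)$ from all their endpoints.

\begin{claim}\label{cl:order}
Let $H$ be a half-circle that is a union of bins. The significant slices with directions in $H$ either all precede or all follow the other significant slices.
\end{claim}
\begin{proof}
Let $v$ be the midpoint of $H$. For a significant slice,
\[ h|g_k\cdot v|\geq hr^{-2}\sin(\eta/(2r))\geq hr^{-5}>2E. \]
By~\eqref{eq:linear}, $F_{S_k}(\ell_{w+hv})-F_{S_k}(\ell_w)$ has the sign of $g_k\cdot v$. By~\eqref{eq:sign}, the affine function $\ell_{w+hv}-\ell_w$ has this sign at the abscissa of a point of $S_k$. This function changes sign at most once.
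\end{proof}

The mass of a bin is the total mass of the significant slices with directions in it. One of the intervals $[\eta^{3i+3},\eta^{3i})$, $1\leq i\leq J+1$, contains the mass of no bin. For such an $i$, put $\tau=\eta^{3i}$. The choice of $r$ ensures that
\begin{equation}\label{eq:r}
1/r\leq\eta\tau^2.
\end{equation}
A bin of mass at least $\tau$ is \emph{heavy}, and so are the significant slices in it and their directions. All other slices are \emph{light}. Their total mass is at most $J\eta^3\tau+1/r\leq\eta\tau$.

The terms of~\eqref{eq:dets} that involve a light slice add up to at most $\eta\tau\Gamma\leq1/2$. Since $\sum_{k<l}|g_k||g_l|\leq\Gamma^2/2$, two heavy directions form an angle whose sine is at least $\Gamma^{-2}=\gamma$. Let $Z$ be the shorter arc between them. Its length is between $\gamma$ and $\pi-\gamma$.

\begin{lemma}\label{lem:nogap}
Consecutive heavy directions in $Z$ are at angular distance at most $\sigma$.
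\end{lemma}
\begin{proof}
Suppose that two consecutive heavy directions are more than $\sigma$ apart. Let $K$ and $K'$ be the index sets of the heavy slices in their two bins. For $k\in K$ and $l\in K'$, the angle between $g_k$ and $g_l$ lies in $[\sigma-2\eta,\pi-\gamma+2\eta]$. Its sine is at least $\sigma/2$, and all the determinants $\det(g_k,g_l)$ have the same sign.

By Claim~\ref{cl:order}, we may assume that all of $K$ precedes all of $K'$. Choose the largest $i\in K$ and the smallest $j\in K'$ such that
\[ M:=\sum_{k\in K,\ k\geq i}|g_k|\geq\tau \qquad\text{and}\qquad M':=\sum_{k\in K',\ k\leq j}|g_k|\geq\tau. \]
Put $m=\max K$, $X=S_i\cup\cdots\cup S_m$, and $Y=S_{m+1}\cup\cdots\cup S_j$.

The two bins and the bins between them form an arc shorter than $\pi$, which is the intersection of two half-circles as in Claim~\ref{cl:order}. So every significant slice between $S_i$ and $S_j$ has its direction in this arc, and none of the intermediate bins is heavy. Thus each slice of $X$ is light or indexed by $K$, and each slice of $Y$ is light or indexed by $K'$. It follows that
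\[ |\det(g_X,g_Y)|\geq\frac\sigma2MM'-\eta\tau(M+M'+\eta\tau)\geq\Big(\frac\sigma2-3\eta\Big)MM'\geq\frac\sigma8MM'. \]
By~\eqref{eq:r}, this exceeds $r^{-2}$. Let $T$ be the number of lines in the window that are spanned by $X$ or by $Y$. Lemma~\ref{lem:count}(iii) gives
\begin{equation}\label{eq:Tlower}
T\geq\frac{\sigma MM'h^2}{144D}.
\end{equation}

For an upper bound, we sum $|\det(g_k,g_l)|$ over the pairs of slices that lie both in $X$ or both in $Y$. By the maximality of $i$, the slices indexed by $K$ after $S_i$ have total mass less than $\tau$. Two directions in one bin differ by at most $\eta$. So the pairs within $K$ contribute at most $\eta\tau M$, and similarly those within $K'$ contribute at most $\eta\tau M'$. The pairs involving a light slice contribute at most $\eta\tau(M+M'+\eta\tau)$. The whole sum is at most $5\eta MM'$.

Apply Lemma~\ref{lem:count}(i) to these pairs, and Lemma~\ref{lem:window}(iii) to the lines spanned by single slices. Together with~\eqref{eq:r}, this gives
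\[ T\leq\big(20\eta MM'+r^{-12}+512/r\big)h^2\leq533\,\eta MM'h^2. \]
Since $144\cdot533<10^5$ and $\eta\leq\sigma/(10^5D)$, this contradicts~\eqref{eq:Tlower}.
\end{proof}

\subsection{Placing the grid}

Let $e_2$ be the midpoint of $Z$, and let $e_1$ be a unit vector orthogonal to it. For a heavy slice whose direction is within $\gamma/2$ of $e_2$, write
\[ g_k=\omega_k(t_ke_1+e_2),\qquad\text{where } \omega_k\geq r^{-2}/2. \]
We work in an auxiliary plane with coordinates $(t,y)$. A \emph{model line} is a function $\lambda(t)=v_1t+v_2$ with $|v_1|,|v_2|\leq1/4$. It corresponds to the line $\widehat\lambda=\ell_{w+h(v_1e_1+v_2e_2)}$ in the plane of $P$. By~\eqref{eq:linear}, $F_{S_k}(\widehat\lambda)$ is within $E$ of $\Lambda_k(w)+h\omega_k\lambda(t_k)$. Since $\mu/4\geq1/r$, any two model lines satisfy
\begin{equation}\label{eq:model}
\lambda_2(t_k)-\lambda_1(t_k)\geq\mu/4\quad\Longrightarrow\quad F_{S_k}(\widehat\lambda_2)>F_{S_k}(\widehat\lambda_1).
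\end{equation}

\begin{claim}\label{cl:point}
Let $|t|\leq0.4\gamma$ and $|y|\leq\gamma$. There are a heavy slice $S_k$ with $|t_k-t|\leq8\sigma$ and a point $p\in S_k$ such that, for every model line $\lambda$, the point $p$ lies strictly below $\widehat\lambda$ if $\lambda(t)\geq y+\mu$, and strictly above $\widehat\lambda$ if $\lambda(t)\leq y-\mu$.
\end{claim}
\begin{proof}
Measure angles from $e_2$ towards $e_1$. The arc $[\arctan t,\arctan t+4\sigma]$ is within $\gamma/2$ of $e_2$, so it lies in $Z$. By Lemma~\ref{lem:nogap}, it contains the directions of three heavy slices $S_i<S_k<S_j$. Each of $t_i,t_k,t_j$ is within $8\sigma$ of $t$.

Let $\lambda_\pm$ be the constant functions $y\pm\mu/2$. By~\eqref{eq:model} and~\eqref{eq:sign}, some $p\in S_k$ lies on or above $\widehat\lambda_-$ and strictly below $\widehat\lambda_+$.

Suppose that $\lambda(t)\geq y+\mu$. Then $\lambda-\lambda_+$ is at least $\mu/2-2\sigma\geq\mu/4$ at both $t_i$ and $t_j$. By~\eqref{eq:model} and~\eqref{eq:sign}, $\widehat\lambda$ is above $\widehat\lambda_+$ at the abscissas of a point of $S_i$ and a point of $S_j$. The same then holds at the abscissa of $p$, so $p$ is strictly below $\widehat\lambda$. The other case is symmetric.
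\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:find}.}
Map $G(N)$ into the auxiliary plane by
\[ (i,j)\longmapsto(t,y)=\big(\kappa((2N+1)i+j),\ \kappa^2j\big). \]
This linear map has determinant $(2N+1)\mu>0$. The images satisfy $|t|\leq0.4\gamma$ and $|y|\leq\gamma$, and their $t$-coordinates differ pairwise by at least $\kappa$. The lines that they span have slopes at most $2N\kappa\leq\gamma$ in absolute value. For $z\in G(N)$, let $\varphi(z)\in P$ be the point that Claim~\ref{cl:point} provides for the image of $z$.

Consider three grid points $z_1,z_2,z_3$ in increasing order of $t$. The directions of their slices occur in the same order and are more than $\eta$ apart. By Claim~\ref{cl:order}, neither the first nor the third slice lies between the other two. So $\varphi(z_2)$ lies between $\varphi(z_1)$ and $\varphi(z_3)$ in the left-to-right order. As this holds for all triples, $\varphi$ either preserves the entire order by $t$ or reverses it.

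Suppose that the three grid points are not collinear. Their images span a triangle of area at least $(2N+1)\mu/2$ and width less than $1$. The image of $z_2$ is therefore at vertical distance at least $2\mu$ from the line through the other two images. Translate this line vertically by $\mu$ towards the image of $z_2$. The result is a model line $\lambda$. By Claim~\ref{cl:point}, $\widehat\lambda$ separates $\varphi(z_2)$ from $\varphi(z_1)$ and $\varphi(z_3)$, with the same sides as in the auxiliary plane. Hence $\varphi(z_2)$ is above the segment $\varphi(z_1)\varphi(z_3)$ exactly when the corresponding statement holds for the three images.

Thus $\varphi$ either preserves the orientations of all noncollinear triples or reverses all of them. In the second case, compose it with the reflection $(i,j)\mapsto(-i,j)$ of the grid. \qed

\section{Lower bounds: Proofs of Theorems~\ref{thm:main} and~\ref{thm:dense}}

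\noindent\textbf{Proof of Theorem~\ref{thm:main}.}
Let $D=\max\{2,\deg(P)\}$. By Theorem~\ref{thm:force}, there is an integer $N\geq2$ with $N=O(D^{20})$ such that $P$ contains no perturbed $N$-grid. Theorem~\ref{thm:find} then implies
\[ \log\log n<CDN^6\log(DN)=O(D^{121}\log D)=O(D^{122}), \]
as required. \qed

\smallskip\noindent\textbf{Proof of Theorem~\ref{thm:dense}.}
We use a known subdivision argument; compare~\cite{Du11}. Let $L=\lfloor(\log n)^{5/11}\rfloor$ and $k=10(2L+1)$. Enclose $P$ in a half-open square of side $2\alpha\sqrt n$. Subdivide it recursively into $k\times k$ equal cells, for the smallest number $t$ of rounds such that $k^t\geq4\alpha\sqrt n$. Each final cell contains at most one point of $P$. If every subdivided cell had an empty child, then
\[ n\leq(k^2-1)^t\leq k^{2t}e^{-t/k^2}\leq16\alpha^2k^2n\,e^{-t/k^2}. \]
This would give $t=O_\alpha(k^2\log k)$, which contradicts $t=\Omega(\log n/\log k)$ for large $n$. So some cell has no empty child. Take one point from each of its children that lies in every tenth row and every tenth column. After a similarity, these points are within $1/10$ of the points of $G(L)$, and Lemma~\ref{lem:shadow} applies. \qed

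\smallskip\noindent\textbf{Generalization to higher dimensions.}

\begin{theorem}
Fix $d\geq2$. Every set of $n$ points in $\RR^d$ with no $d+1$ on a hyperplane spans $\Omega\big((\log\log n)^{1/122}\big)$ empty $d$-simplices with a common facet.
\end{theorem}
\begin{proof}
We use induction on $d$, starting from Theorem~\ref{thm:main}. Let $p$ be a vertex of the convex hull. Project the other points from $p$ onto a hyperplane that separates them from $p$. We obtain $n-1$ points in $\RR^{d-1}$ with no $d$ on a hyperplane. The preimages of the vertices of an empty simplex, together with $p$, span an empty $d$-simplex. Simplices with a common facet lift to simplices with a common facet.
\end{proof}

\section{Concluding remarks}

The minimum of $\deg(P)$ over all $n$-element sets is now known to lie between a power of $\log\log n$ and $O(\sqrt n)$. Theorem~\ref{thm:force} loses only a polynomial. Both logarithms arise in Section~\ref{sec:find}, one in the choice of the scale and one in the choice of the threshold $\tau$. Our proof leaves the following questions unanswered.

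\begin{enumerate}
\item Is $\deg(P)=\Omega(n^{c})$ for some $c>0$? Does this hold at least for density-restricted sets?
\item For every fixed $D$, does every large set have $\Omega_D(n^2)$ pairs of degree at least $D$?
\item Does the mean of the squared degrees of the pairs tend to infinity with $n$? This would strengthen Conjecture~\ref{con:barany}.
\end{enumerate}

\end{document}
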